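\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RPsi}{\mathrm{R}\Psi}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\CM}{\mathrm{CM}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
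\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Metric invariance of the \L ojasiewicz exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the \L ojasiewicz exponent of an isolated complex hypersurface singularity, in any dimension, is preserved by ambient bi-Lipschitz homeomorphisms of zero sets, and even by quasiconformal ones. This answers the metric form of a question of Teissier. Following Forey's approach to motivic local density, we give the tangent cone multiplicities coming from a Grothendieck group. We show that their Euler integral over the space of directions is invariant, and that it is the alternating sum of the Jacobian Newton polygons of the generic linear sections. As a further application, the alternating sum of the Milnor numbers of the proper generic linear sections is invariant.
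\end{abstract}

\maketitle

\section{Introduction}

Let $f:(\Cc^n,0)\to(\Cc,0)$ be a holomorphic germ with an isolated critical point. Its \L ojasiewicz exponent is
\[
L(f)=\inf\{\theta \mid |\nabla f(x)|\geq C|x|^\theta \text{ near } 0, \text{ for some } C>0\}.
\]
In \cite{Te77}, Teissier computes $L(f)$ on a generic polar curve and shows that it governs the order of topological determinacy of $f$. He proves that it is constant in $\mu^*$-constant families, and that it depends only on the embedded topological type of $f^{-1}(0)$ when $n=2$. He then asks whether it is constant in $\mu$-constant families. This has grown into the question of which equivalences between zero sets preserve $L(f)$. For weighted homogeneous surfaces, Krasi\'nski, Oleksik and P\l oski prove its topological invariance in \cite{KOP}.

The same question for the multiplicity is due to Zariski. A counterexample to its topological form is announced in \cite{OAI}. Its metric form, where the ambient homeomorphism is bi-Lipschitz, is proved for $n\leq 3$ by Fernandes and Sampaio \cite{FS} and for $n=4$ by Sampaio \cite{Sa26}.

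The metric form of Teissier's question asks whether $L(f)=L(g)$ whenever a bi-Lipschitz germ $\varphi$ of $(\Cc^n,0)$ sends $f^{-1}(0)$ onto $g^{-1}(0)$. For normal surfaces, Neumann and Pichon recover the geometry of the generic polar curve from the outer metric \cite{NP}. In arbitrary dimension, Bivi\`a-Ausina and Fukui \cite{BF} obtain $L(f)=L(g)$ when the \emph{functions} are bi-Lipschitz equivalent, for instance when $f=g\circ\varphi$; see \cite{ADS} for an extension to toric varieties. Their method compares $|\nabla f|$ with $|\nabla g|\circ\varphi$. They point out that, if only the zero sets correspond, they do not know whether $|g\circ\varphi|/|f|$ is bounded away from $0$ and $\infty$. Such a bound would already imply the equality of the multiplicities.

Our starting point is the theory of local densities. Thie \cite{Thie} and Kurdyka and Raby \cite{KR} compute the density of a germ on its tangent cone, endowed with integer multiplicities. Forey observes in \cite{Forey} that in the motivic setting integers are too coarse. He takes as multiplicity at a point of the cone the class, in a Grothendieck semiring, of the family of branches lying over that point, and he recovers the density by integrating these classes over the cone.

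In this paper we carry this idea over to Teissier's question, and we answer its metric form in every dimension. \emph{If $f$ and $g$ have isolated critical points, and if a bi-Lipschitz or quasiconformal germ of homeomorphism of $(\Cc^n,0)$ sends $f^{-1}(0)$ onto $g^{-1}(0)$, then $L(f)=L(g)$.} This is Theorem \ref{thm-loj}. No relation between the values of $f$ and $g$ is assumed, and the homeomorphism need not be subanalytic. To our knowledge the bi-Lipschitz statement is new for all $n\geq 4$, and the quasiconformal one for all $n\geq 3$. We do not address arbitrary homeomorphisms.

Here is the construction. Over a direction $p$, the deformation to the tangent cone has a nearby fiber. We take its cohomology with coefficients in a local system having monodromy $t$ around $f^{-1}(0)$, where $t$ is an indeterminate. Turning $p$ once around the origin gives an automorphism of this cohomology, whose eigenvalues have the form $c\,t^{\pm a}$ with $a$ rational. The multiplicity $\CM_f(p)$ is the class of this automorphism, of which we retain only the exponents $a$. It is a finite sum of Dirac masses with integer coefficients, and we set
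\[
\nu_f=\int_{\Pp^{n-1}}\CM_f\,d\chi .
\]
For the cusp $y^2=x^3$ one finds $\nu_f=\delta_2-\delta_3$.

Our main Theorem \ref{thm-main} states that $\nu_f$ is invariant. The difficulty is that a tangent map of $\varphi$ does not respect complex lines, so that $\CM_f$ and $\CM_g$ are defined by two unrelated circle actions. We show that the orbits of these actions are rationally homologous, up to sign, on every stratum that contributes to the Euler integral. We then prove that
\[
\nu_f=P_0(f)-P_1(f)+\dots+(-1)^{n-1}P_{n-1}(f),
\]
where $P_k(f)$ records the polar quotients of a generic section of dimension $k+1$. Cancellations do occur in this sum, but not at $L(f)+1$ when $L(f)>1$.

Several ingredients come from elsewhere. Tangent maps of bi-Lipschitz germs were introduced in this subject by Sampaio \cite{Sa16}. The sheaf on the tangent cone is Verdier's specialization \cite{Ve}, and we compute it by the method of A'Campo \cite{AC}, in the twisted form studied by Sabbah \cite{Sab}. For plane curves, the reading of polar quotients as linking numbers goes back to L\^e, Michel and Weber \cite{LMW}.

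Section \ref{sec-prelim} collects what we need on tangent maps, nearby cycles and polar invariants. In Section \ref{sec-cone} we define the multiplicities and state the main theorem. Section \ref{sec-homeo} studies homeomorphisms between algebraic cones, and Section \ref{sec-proof} contains the proof of the main theorem. In Section \ref{sec-appl} we compute $\nu_f$ for isolated singularities and deduce the invariance of the \L ojasiewicz exponent.

\section{Preliminaries}
\label{sec-prelim}

We write $\chi$ for the Euler characteristic with compact supports. On complex algebraic varieties it agrees with the ordinary one. If $c$ is a constructible function with values in an abelian group, we put $\int c\,d\chi=\sum_a\chi(c^{-1}(a))\,a$. The maximal ideal of $\cO_{\Cc^n,0}$ is denoted by $\mm$.

\subsection{Tangent maps}

\begin{definition}
\label{def-tangent}
Let $\varphi:(\Cc^n,0)\to(\Cc^n,0)$ be a germ of homeomorphism. A \emph{tangent map} of $\varphi$ is a homeomorphism $\psi$ of $\Cc^n\setminus\{0\}$ with the following property. There are sequences of positive reals $r_j$ and $r'_j$ tending to $0$ such that the maps
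\[
\varphi_j(y)=\varphi(r_jy)/r'_j
\]
satisfy $\varphi_j\to\psi$ and $\varphi_j^{-1}\to\psi^{-1}$, uniformly on compact subsets of $\Cc^n\setminus\{0\}$.
\end{definition}

\begin{example}
\label{ex-tangent}
\begin{enumerate}
\item A bi-Lipschitz germ has a tangent map. Take $r_j=r'_j$ and apply the Arzel\`a--Ascoli theorem, as in \cite{Sa16}.
\item A quasiconformal germ has a tangent map. Fix a unit vector $e$ and take $r'_j=|\varphi(r_je)|$. The $\varphi_j$ are uniformly quasiconformal on balls exhausting $\Cc^n$, fix $0$, and send $e$ to the unit sphere. By the compactness theorems of \cite[\S\S19--21]{Va}, a subsequence converges, together with its inverses, to a quasiconformal homeomorphism of $\Cc^n$.
\end{enumerate}
\end{example}

\subsection{Recap on nearby cycles}

Let $\kk$ be the field of Puiseux series in $t$ over $\Cc$. It is algebraically closed, and carries a valuation $v$ with $v(t)=1$ and $v(\Cc^\times)=0$. Let $\cL$ be the local system of rank one over $\kk$ on $\Cc^\times$ with monodromy $t$. If $h$ is a holomorphic function, we write $\cF_h$ for the sheaf $h^*\cL$ on $\{h\neq0\}$, extended by zero.

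\begin{definition}
Let $V=\bigoplus V^i$ be a finite-dimensional graded $\kk$-vector space and $T$ a graded automorphism of $V$. The \emph{weight} of $(V,T)$ is the signed measure
\[
\wt(V,T)=\sum_i(-1)^i\sum_x\delta_{|v(x)|},
\]
where $x$ runs over the eigenvalues of $T$ on $V^i$, repeated according to their multiplicity.
\end{definition}

The weight is additive in long exact sequences, so it depends only on the class of $(V,T)$ in the Grothendieck group of vector spaces with an automorphism. It is unchanged if $T$ is replaced by $T^{-1}$.

Let $u$ be a holomorphic function and $\cF$ a constructible complex. We denote by $\RPsi_u\cF$ the complex of nearby cycles on $u^{-1}(0)$ and by $T$ its monodromy. We use the following standard facts, for which we refer to \cite[\S4.2]{Di}.
\begin{itemize}
\item The functor $\RPsi_u$ depends only on the restriction of $\cF$ to $\{u\neq0\}$. It preserves constructibility and distinguished triangles, and it commutes with proper direct images and with pull-backs by submersions.
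\item The stalk of $\RPsi_u\cF$ at $z$ is the cohomology of $\cF$ on the Milnor fiber $\{u=r\}\cap B(z,\epsilon)$, for $0<r\ll\epsilon\ll1$. These fibers form a trivial family for small $r>0$. Hence $\RPsi_u\cF$ can be computed from the restriction of $\cF$ to the set where $u$ is real and positive.
\end{itemize}

The next lemma is a variant of A'Campo's formula \cite{AC,Sab}.

\begin{lemma}
\label{lem-acampo}
Let $u$ and $h$ be holomorphic functions on a complex manifold $M$, and let $D=\bigcup D_i$ be a simple normal crossings divisor containing the zeros of $uh$. Let $m_i$ and $N_i$ be the orders of $u$ and $h$ along $D_i$, and put $D_i^\circ=D_i\setminus\bigcup_{j\neq i}D_j$. Let $\cV$ be a complex local system of rank $\rho$ on $M\setminus D$, extended by zero. Then for every compact analytic set $K\subseteq u^{-1}(0)$,
\[
\wt\big(H^*(K,\RPsi_u(\cV\otimes\cF_h)),T\big)=\rho\sum_{m_i>0}m_i\,\chi(K\cap D_i^\circ)\,\delta_{N_i/m_i}.
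\]
\end{lemma}

\begin{proof}
The cohomology sheaves of the nearby cycles are constructible and split into generalized eigenspaces of $T$. So the left-hand side is the Euler integral over $K$ of the weights of the stalks.

Let $z\in K$, and let $I$ index the components of $D$ through $z$. Choose coordinates at $z$ in which $D_i=\{z_i=0\}$ and $u=\prod_{i\in I}z_i^{m_i}$. The local fundamental group of $M\setminus D$ is abelian, so near $z$ the sheaf $\cV$ has a filtration with quotients of rank one. We may thus assume $\rho=1$.

Suppose that $m_i=0$ for some $i\in I$. Then the Milnor fiber has the $z_i$-disc as a factor, on which the sheaf is a local system extended by zero at the center. Such a sheaf has no cohomology on the disc, and the stalk vanishes.

Otherwise the Milnor fiber has the homotopy type of a disjoint union of tori of dimension $|I|-1$, and the geometric monodromy is a translation. The cohomology is then $H^0\otimes\bigwedge^*\kk^{|I|-1}$, with $T$ acting only on the first factor. If $|I|\geq2$, its weight is zero. If $I=\{i\}$, the Milnor fiber has $m_i$ contractible components, which are permuted cyclically. In this case $T^{m_i}$ is the multiplication by $(c\,t^{N_i})^{\pm1}$ for some $c\in\Cc^\times$, and the weight is $m_i\delta_{N_i/m_i}$.
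\end{proof}

\subsection{Polar invariants}

Let $f$ have an isolated critical point, and let $J(f)$ be its Jacobian ideal. We write $\mu^{(k)}(f)$ for the Milnor number of the restriction of $f$ to a generic linear subspace of dimension $k$, with $\mu^{(0)}(f)=1$.

Let $\ell$ be a generic linear form, with kernel $H$. The polar curve $\Gamma$ is defined by the vanishing of the derivatives of $f$ in the directions of $H$. When $n=1$ it is the whole line. We encode the Jacobian Newton polygon of $f$ by the measure
\[
P(f)=\sum_\gamma\mult(\gamma)\,\delta_{\ord_\gamma(f)/\mult(\gamma)},
\]
where $\gamma$ runs over the branches of $\Gamma$. For $0\leq k\leq n-1$, we let $P_k(f)$ be the measure $P$ of the restriction of $f$ to a generic linear subspace of dimension $k+1$. In particular $P_0(f)=\delta_d$, where $d$ is the multiplicity of $f$.

\begin{theorem}[Teissier {\cite[Ch.~I, \S2]{Te73}, \cite[\S1]{Te77}}]
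\label{thm-teissier}
For generic $\ell$ the following hold.
\begin{enumerate}
\item The curve $\Gamma$ is reduced, and each of its branches satisfies $\ord_\gamma(\ell)=\mult(\gamma)$ and $\ord_\gamma(f)<\infty$. The measure $P(f)$ does not depend on $\ell$ and has total mass $\mu^{(n-1)}(f)$.
\item The largest point of $\supp P(f)$ is $L(f)+1$.
\item If $n\geq2$, then $f_{|H}$ has an isolated critical point, and $J(f)\cO_H$ is integral over $J(f_{|H})$.
\end{enumerate}
\end{theorem}

\section{Tangent cone with multiplicities}
\label{sec-cone}

In this section $f:(\Cc^n,0)\to(\Cc,0)$ is any nonzero holomorphic germ, defined on a small ball $B$, and $X=f^{-1}(0)$.

By a \emph{cone} we mean an algebraically constructible subset $\Sigma$ of $\Cc^n\setminus\{0\}$ that is stable under $\Cc^\times$. Its image in $\Pp^{n-1}$ is denoted by $\Pp\Sigma$. For $p\neq0$, we write $[p]$ for the image of $p$, and $\alpha_p$ for the loop $\theta\mapsto e^{i\theta}p$, $0\leq\theta\leq2\pi$.

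\subsection{Deformation to the tangent cone}

Consider the space of pairs $(y,\lambda)\in(\Cc^n\setminus\{0\})\times\Cc$ with $\lambda y\in B$, and the map $q(y,\lambda)=\lambda y$. We identify the fiber $\{\lambda=0\}$ with $\Cc^n\setminus\{0\}$, and we set
\[
\cH^i_f=\cH^i\big(\RPsi_\lambda(q^*\cF_f)\big).
\]
For $r>0$, put $f_r(y)=f(ry)$. The sheaf $\cH^i_f$ is associated with the presheaf
\begin{equation}
\label{eq-presheaf}
U\longmapsto\varinjlim_{\eta\to0}H^i\big(U\times(0,\eta),q^*\cF_f\big).
\end{equation}
For $U=B(p,\epsilon)$ with $\epsilon$ small, this group is the stalk at $p$. For $r$ small with respect to $\epsilon$, restriction to $\lambda=r$ gives an isomorphism
\begin{equation}
\label{eq-stalk}
\cH^i_{f,p}\simeq H^i\big(B(p,\epsilon),\cF_{f_r}\big).
\end{equation}

To compute these sheaves, fix a projective log resolution $\pi:M\to B$ of the ideal $f\mm$ that is an isomorphism over $B\setminus X$. Write $\pi^{-1}(X)=\bigcup D_i$, and let $m_i$ and $N_i$ be the orders of $\mm$ and $f$ along $D_i$. The map $\pi$ factors as $b\circ\sigma$, where $b$ is the blow-up of the origin. In particular $\sigma$ maps $E=\pi^{-1}(0)=\bigcup_{m_i>0}D_i$ to $\Pp^{n-1}$.

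\begin{proposition}
\label{prop-mult}
There is a finite partition of $\Cc^n\setminus\{0\}$ into cones on which all the sheaves $\cH^i_f$ are locally constant. For every $p$, the monodromy along $\alpha_p$ satisfies
\[
\wt(\cH^*_{f,p},\alpha_p)=\sum_{m_i>0}m_i\,\chi\big(D_i^\circ\cap\sigma^{-1}([p])\big)\,\delta_{N_i/m_i}.
\]
\end{proposition}

\begin{proof}
We may work where $y_1\neq0$. Let $(u,y')$ be the coordinates on the blow-up for which $b(u,y')=u\cdot(1,y')$. Then $q$ is the composition of $b$ with the submersion
\[
(y,\lambda)\longmapsto(u,y')=(\lambda y_1,\,y_2/y_1,\dots,y_n/y_1),
\]
and $\lambda=u/y_1$. So a local choice of $\log y_1$ identifies $\RPsi_\lambda(q^*\cF_f)$ with the pull-back of the complex
\[
\RPsi_u(\cF_{f\circ b})=\mathrm{R}\sigma_*\RPsi_{u\circ\sigma}(\cF_{f\circ\pi}),
\]
which lives on a chart of $\Pp^{n-1}$. When $\lambda$ is fixed and $y$ runs along $\alpha_p$, the coordinate $u$ turns once around $0$. The monodromy along $\alpha_p$ is therefore $T^{\pm1}$. The formula now follows from Lemma \ref{lem-acampo}, with $K=\sigma^{-1}([p])$.

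The cohomology sheaves of $\RPsi_{u\circ\sigma}(\cF_{f\circ\pi})$ are locally constant on the normal crossings strata contained in $E$. Choose algebraic Whitney stratifications of $E$, refining these strata, and of $\Pp^{n-1}$, for which $\sigma$ is a stratified map. The direct images are locally constant on the strata of $\Pp^{n-1}$, and the cones over these strata form the required partition.
\end{proof}

\subsection{Multiplicities}

\begin{definition}
The \emph{multiplicity} of $f$ in the direction $p$ is
\[
\CM_f(p)=\wt(\cH^*_{f,p},\alpha_p).
\]
By Proposition \ref{prop-mult} it is a constructible function of $[p]$. We set
\[
\nu_f=\int_{\Pp^{n-1}}\CM_f\,d\chi.
\]
\end{definition}

Applying Fubini's theorem to $\sigma$ gives
\begin{equation}
\label{eq-nu}
\nu_f=\sum_{m_i>0}m_i\,\chi(D_i^\circ)\,\delta_{N_i/m_i}.
\end{equation}
Neither $\CM_f$ nor $\nu_f$ changes if $\cL$ is replaced by $\cL^{-1}$. Outside the tangent cone of $X$ one has $\CM_f=\delta_d$, where $d$ is the multiplicity of $f$. All further information is thus carried by the tangent cone.

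\begin{example}
Let $f=y^2-x^3$. The three exceptional curves of the minimal resolution have $(N_i,m_i)=(2,1)$, $(3,1)$ and $(6,2)$, with $\chi(D_i^\circ)=1$, $1$ and $-1$. The last two lie over the tangent line, so on this line
\[
\CM_f=\delta_3-2\delta_3=-\delta_3 .
\]
The other directions form an affine line, hence $\nu_f=\delta_2-\delta_3$. The integer multiplicity of the tangent line is $2$, as it is for every curve $y^2=x^k$ with $k\geq3$. It does not see the exponent $3=L(f)+1$.
\end{example}

Our main theorem, proved in Section \ref{sec-proof}, does not require the singularities to be isolated.

\begin{theorem}
\label{thm-main}
Let $f,g:(\Cc^n,0)\to(\Cc,0)$ be irreducible holomorphic germs. Let $\varphi$ be a germ of homeomorphism of $(\Cc^n,0)$ sending $f^{-1}(0)$ onto $g^{-1}(0)$. If $\varphi$ has a tangent map, then
\[
\nu_f=\nu_g.
\]
\end{theorem}

\section{Homeomorphisms between cones}
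\label{sec-homeo}

In this section $\psi$ is an arbitrary homeomorphism of $\Cc^n\setminus\{0\}$.

\begin{definition}
A \emph{$\psi$-cone} is a cone $\Sigma$ such that $\psi(\Sigma)$ is also a cone.
\end{definition}

The $\psi$-cones are stable under Boolean operations, under closure in $\Cc^n\setminus\{0\}$, and under passing to connected components. The map $\psi$ need not induce any map from $\Pp\Sigma$ to $\Pp\psi(\Sigma)$, and these two varieties may have different degrees \cite{BFSV}. Their Euler characteristics agree nevertheless. For smooth hypersurfaces a statement of this kind appears in \cite{FJS}. The general case rests on the classical computation of the intersection cohomology of a cone.

\begin{lemma}
\label{lem-euler}
For every $\psi$-cone $\Sigma$, we have $\chi(\Pp\Sigma)=\chi(\Pp\psi(\Sigma))$.
\end{lemma}

\begin{proof}
We argue by induction on the dimension of $\Sigma$, which is also that of $\psi(\Sigma)$. Let $Z$ be the union of the irreducible components of maximal dimension of $\overline\Sigma$. It is the set of points where $\overline\Sigma$ has maximal local topological dimension, so it is a $\psi$-cone. It differs from $\Sigma$ by $\psi$-cones of smaller dimension. It is therefore enough to treat $Z$.

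The variety $V=\Pp Z$ is projective, of pure dimension $k$. Let $\IC_Z$ be the rational intersection complex of $Z$, normalized to be the constant sheaf in degree $0$ on the smooth locus. It is the pull-back of $\IC_V$. By the topological invariance of the intersection complex \cite[\S4]{GM}, it is also the pull-back of $\IC_{\psi(Z)}$ by $\psi$.

Consequently the level sets of the function $c(p)=\chi(\IC_{Z,p})$ are $\psi$-cones, and those on which $c\neq1$ have smaller dimension. With $b_i=\dim\IH^i(V)$, we have
\[
\sum_i(-1)^ib_i=\int_Vc\,d\chi=\chi(V)+\sum_{a\neq1}(a-1)\,\chi\big(\Pp\{c=a\}\big).
\]
By induction, the last sum is the same for $Z$ and for $\psi(Z)$.

It remains to see that the $b_i$ are determined by the topology of $Z$. By the hard Lefschetz theorem for intersection cohomology \cite[6.2.10]{BBD}, we have $b_i=b_{2k-i}$, and the hyperplane class maps $\IH^{i-2}(V)$ injectively into $\IH^i(V)$ for $i\leq k+1$. The Gysin sequence of the $\Cc^\times$-bundle $Z\to V$ then gives
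\[
\dim\IH^i(Z)=b_i-b_{i-2}\qquad\text{for } i\leq k.
\]
These relations determine all the $b_i$.
\end{proof}

Let $\Sigma$ be a connected, locally closed $\psi$-cone and let $p\in\Sigma$. Besides $\alpha=\alpha_p$, we have the loop $\beta=\psi^{-1}(\alpha_{\psi(p)})$. Each of them is an orbit of a circle action on $\Sigma$, hence is central in $\pi_1(\Sigma,p)$. The next lemma compares them. When $\Sigma$ is the complement of an irreducible homogeneous hypersurface, it recovers the equality of degrees obtained in \cite{FS} by means of Lefschetz numbers.

\begin{lemma}
\label{lem-loops}
Suppose that $\chi(\Pp\Sigma)\neq0$. Then $|c(\alpha)|=|c(\beta)|$ for every homomorphism $c:\pi_1(\Sigma,p)\to\Qq$.
\end{lemma}

\begin{proof}
The spaces $\Sigma$ and $\Pp\Sigma$ have the homotopy type of finite complexes. After multiplying $c$ by a positive integer, we may therefore assume that it takes values in $\Zz$. Let $\widetilde\Sigma\to\Sigma$ be the associated covering with group $\Zz$, which may be disconnected.

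Suppose that $c(\alpha)\neq0$. Then $\widetilde\Sigma\to\Pp\Sigma$ is a fiber bundle whose fiber has $|c(\alpha)|$ components, all contractible. So $H_*(\widetilde\Sigma,\Qq)$ is finite-dimensional, with Euler characteristic $|c(\alpha)|\,\chi(\Pp\Sigma)$.

Suppose that $c(\alpha)=0$. Then $c$ factors through $\pi_1(\Pp\Sigma)$, and $\widetilde\Sigma$ is a principal $\Cc^\times$-bundle over the corresponding covering $S$ of $\Pp\Sigma$. The $H_i(S,\Qq)$ are finitely generated modules over the group ring $\Qq[\Zz]$, and the alternating sum of their ranks is $\chi(\Pp\Sigma)\neq0$. So there is a largest $i$ for which $H_i(S,\Qq)$ has infinite dimension over $\Qq$. The Gysin sequence
\[
H_{i+2}(S,\Qq)\longrightarrow H_i(S,\Qq)\longrightarrow H_{i+1}(\widetilde\Sigma,\Qq)
\]
shows that $H_*(\widetilde\Sigma,\Qq)$ is infinite-dimensional.

In both cases, the number $|c(\alpha)|\,\chi(\Pp\Sigma)$ is determined by the space $\widetilde\Sigma$. By Lemma \ref{lem-euler}, $\chi(\Pp\psi(\Sigma))=\chi(\Pp\Sigma)\neq0$, so the same reasoning applies to $\psi(\Sigma)$. It gives $|c(\alpha)|\,\chi(\Pp\Sigma)=|c(\beta)|\,\chi(\Pp\Sigma)$.
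\end{proof}

\begin{corollary}
\label{cor-weights}
Suppose that $\chi(\Pp\Sigma)\neq0$. Then $\wt(V,\alpha)=\wt(V,\beta)$ for every finite-dimensional representation $V$ of $\pi_1(\Sigma,p)$ over $\kk$.
\end{corollary}

\begin{proof}
Since $\alpha$ and $\beta$ are central, their joint generalized eigenspaces are subrepresentations. We may thus assume that $\alpha$ has a single eigenvalue $x$ and that $\beta$ has a single eigenvalue $x'$. The homomorphism $c=v\circ\det$ satisfies $c(\alpha)=v(x)\dim V$ and $c(\beta)=v(x')\dim V$. By Lemma \ref{lem-loops}, $|v(x)|=|v(x')|$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}
\label{sec-proof}

Put $X=f^{-1}(0)$ and $Y=g^{-1}(0)$. We fix a tangent map $\psi$ of $\varphi$, with $r_j$, $r'_j$ and $\varphi_j$ as in Definition \ref{def-tangent}.

\subsection{Comparison of the two deformations}

Since $f$ is irreducible, Alexander duality shows that $H_1(B\setminus X,\Zz)$ is infinite cyclic for every Milnor ball $B$, generated by a meridian. The map $f$ identifies this group with $H_1(\Cc^\times,\Zz)$. The same holds for $g$.

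Choose Milnor balls $B$ for $f$ and $B',B''$ for $g$ such that $B''\subseteq\varphi(B)\subseteq B'$. The isomorphism $H_1(B''\setminus Y,\Zz)\to H_1(B'\setminus Y,\Zz)$ factors through $H_1(B\setminus X,\Zz)$. So $\varphi$ induces a surjection, hence an isomorphism, from $H_1(B\setminus X,\Zz)$ to $H_1(B'\setminus Y,\Zz)$.

It follows that $\varphi^*g^*\cL\simeq f^*\cL^{\pm1}$ on $B\setminus X$. If the sign is negative, we use $\cL^{-1}$ in all constructions relating to $g$, which does not affect $\nu_g$. We can then fix an isomorphism
\begin{equation}
\label{eq-iso}
\varphi^*\cF_g\simeq\cF_f\quad\text{on } B.
\end{equation}

The convergence of the $\varphi_j$ gives no control of the fine position of the rescaled hypersurfaces. To pass to the limit in \eqref{eq-iso}, we use a nonprincipal ultrafilter $\mathcal{U}$ on the set of indices $j$. Let $\kk'$ be the corresponding ultrapower of $\kk$.

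\begin{proposition}
\label{prop-iso}
For every $i$, the sheaves $\psi^*\cH^i_g\otimes_\kk\kk'$ and $\cH^i_f\otimes_\kk\kk'$ are isomorphic.
\end{proposition}

\begin{proof}
For $U$ open and relatively compact in $\Cc^n\setminus\{0\}$, consider the ultraproduct
\[
A_f(U)=\Big(\prod_jH^i\big(U,\cF_{f_{r_j}}\big)\Big)\Big/\mathcal{U},
\]
whose factors are defined for $j$ large. This is a presheaf of $\kk'$-vector spaces. Let $\mathcal{A}_f$ be the associated sheaf.

Restriction to $\lambda=r_j$ maps the presheaf \eqref{eq-presheaf} to $A_f$. We obtain a morphism $\cH^i_f\otimes\kk'\to\mathcal{A}_f$. By \eqref{eq-stalk} and the finite dimension of $\cH^i_{f,p}$, we have $A_f(B(p,\epsilon))=\cH^i_{f,p}\otimes\kk'$ for all small $\epsilon$. So this morphism is an isomorphism on stalks. In the same way, using the sequence $r'_j$, we get a presheaf $A_g$ whose associated sheaf $\mathcal{A}_g$ is $\cH^i_g\otimes\kk'$.

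Rescaling \eqref{eq-iso} gives isomorphisms $\varphi_j^*\cF_{g_{r'_j}}\simeq\cF_{f_{r_j}}$. If $\psi(\overline U)\subseteq U'$, then $\varphi_j(U)\subseteq U'$ for $j$ large. Pull-back by the $\varphi_j$ therefore defines a map $A_g(U')\to A_f(U)$. These maps are compatible with restrictions, and they define a morphism $\psi^*\mathcal{A}_g\to\mathcal{A}_f$.

Likewise the $\varphi_j^{-1}$ define a morphism in the other direction. On presheaves, the two composites are restriction maps to smaller open sets. Hence they induce the identity on stalks.
\end{proof}

\begin{lemma}
\label{lem-partition}
There is a finite partition of $\Cc^n\setminus\{0\}$ into connected, locally closed $\psi$-cones $\Sigma$ such that, for every $i$, the sheaf $\cH^i_f$ is locally constant on $\Sigma$ and the sheaf $\cH^i_g$ is locally constant on $\psi(\Sigma)$.
\end{lemma}

\begin{proof}
Let $Z$ be a nonempty closed $\psi$-cone. Let $Z^\circ$ be the set of points of $Z$ near which the restrictions to $Z$ of all the $\cH^i_f$ are locally constant.

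By Proposition \ref{prop-mult}, there is an algebraic Whitney stratification of $\Pp Z$, with connected strata, such that the $\cH^i_f$ are locally constant on the cones over the strata. By local topological triviality, $Z^\circ$ is a union of such cones, and it contains those that are open in $Z$. Thus $Z^\circ$ is a cone, open and dense in $Z$.

Local constancy is insensitive to extension of scalars. By Proposition \ref{prop-iso}, $\psi(Z^\circ)$ is therefore the set defined in the same way from $\psi(Z)$ and the $\cH^i_g$, so it is a cone as well. Hence the connected components of $Z^\circ$ are $\psi$-cones with the required properties, and $Z\setminus Z^\circ$ is a closed $\psi$-cone of smaller dimension. We conclude by induction, starting from $Z=\Cc^n\setminus\{0\}$.
\end{proof}

\subsection{Comparison of the integrals}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take the partition of Lemma \ref{lem-partition}, and choose a point $p_\Sigma$ in each part $\Sigma$. The loops $\alpha_p$, for $p\in\Sigma$, are freely homotopic in $\Sigma$. So $\CM_f$ is constant on $\Sigma$, and similarly $\CM_g$ is constant on $\psi(\Sigma)$. With Lemma \ref{lem-euler} we obtain
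\[
\nu_f=\sum_\Sigma\chi(\Pp\Sigma)\,\CM_f(p_\Sigma),\qquad
\nu_g=\sum_\Sigma\chi(\Pp\Sigma)\,\CM_g(\psi(p_\Sigma)).
\]

Fix $\Sigma$ with $\chi(\Pp\Sigma)\neq0$, and let $p=p_\Sigma$. By Proposition \ref{prop-iso}, the monodromy of $\cH^i_g$ along $\alpha_{\psi(p)}$ and that of $\cH^i_f$ along $\beta=\psi^{-1}(\alpha_{\psi(p)})$ are conjugate over $\kk'$. They thus have the same characteristic polynomial. Applying Corollary \ref{cor-weights} to each $\cH^i_{f,p}$ gives
\[
\CM_g(\psi(p))=\wt(\cH^*_{f,p},\beta)=\wt(\cH^*_{f,p},\alpha_p)=\CM_f(p).
\]
The two sums therefore agree term by term.
\end{proof}

\section{Application to the \L ojasiewicz exponent}
\label{sec-appl}

From now on $f$ has an isolated critical point. We choose the resolution $\pi:M\to B$ so that it is an isomorphism over $B\setminus\{0\}$ and so that $J(f)\cO_M$ is invertible.

Let $\ell$ be a generic linear form, with kernel $H$, and let $\widetilde H$ be the strict transform of $H$. Then $\widetilde H$ is a generic member of the base point free linear system of $\mm\cO_M$. By Bertini's theorem, $\widetilde H\cup\bigcup D_i$ has simple normal crossings, and the divisor of $\ell\circ\pi$ is $\widetilde H+\sum m_iD_i$. Moreover $\widetilde H\to H$ is a resolution for $f_{|H}$, with the orders $m_i$ and $N_i$ along the components of $D_i\cap\widetilde H$.

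\subsection{A formula for $\nu_f$}

\begin{proposition}
\label{prop-polar}
We have $\nu_f=\sum_{k=0}^{n-1}(-1)^kP_k(f)$.
\end{proposition}

\begin{proof}
For $n=1$ both sides are $\delta_d$. Let $n\geq2$. By induction, it suffices to prove that $\nu_f-\nu_{f_{|H}}=(-1)^{n-1}P(f)$. Apply \eqref{eq-nu} to $f$ and to $f_{|H}$, then Lemma \ref{lem-acampo} with $u=\ell\circ\pi$ and $K=E$. This gives
\begin{equation}
\label{eq-diff}
\nu_f-\nu_{f_{|H}}=\sum_{m_i>0}m_i\,\chi(D_i^\circ\setminus\widetilde H)\,\delta_{N_i/m_i}=\wt\big((\RPsi_\ell\cF_f)_0,T\big).
\end{equation}

We now compute the right-hand side through the map $\Phi=(\ell,f)$ to $\Cc^2$, with coordinates $(u,w)$ on the target. Since $f_{|H}$ has an isolated critical point, $\Phi$ defines an isolated complete intersection singularity. Choose a small closed ball $\overline B_\epsilon$ and then a small bidisc $W$ such that
\[
\Phi:\overline B_\epsilon\cap\Phi^{-1}(W)\longrightarrow W
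\]
is proper, and is a submersion on the boundary sphere \cite[Ch.~2]{Lo}. Its critical locus is $\Gamma$. Put $\Delta=\Phi(\Gamma)$ and $\mathcal{G}=\mathrm{R}\Phi_*\Cc$.

The cohomology sheaves of $\mathcal{G}$ are locally constant on $W\setminus\Delta$ and on $\Delta\setminus\{0\}$. The curve $\Gamma$ is reduced and $\ell_{|\Gamma}$ is unramified outside $0$. So each point of $\Gamma\setminus\{0\}$ is an ordinary double point of its fiber, which has dimension $n-2$. If $\chi_0$ is the Euler characteristic of a smooth fiber, we get for $z\in W\setminus\{0\}$
\begin{equation}
\label{eq-fiber}
\chi(\mathcal{G}_z)=\chi_0+(-1)^{n-1}\#\big(\Gamma\cap\Phi^{-1}(z)\big).
\end{equation}

On the disc $\{u=r\}$, the sheaf $\cF_w$ is a local system extended by zero at the center. Hence
\begin{equation}
\label{eq-zero}
(\RPsi_u\cF_w)_0=0.
\end{equation}
Near a point of $\Phi^{-1}(0)\setminus\{0\}$, the map $\Phi$ is the projection of a product, and $\cF_f=\Phi^*\cF_w$. By \eqref{eq-zero}, the nearby cycles of $\cF_f$ vanish at such a point. Proper base change and the projection formula now give an isomorphism, compatible with $T$,
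\[
(\RPsi_\ell\cF_f)_0\simeq\big(\RPsi_u(\mathcal{G}\otimes\cF_w)\big)_0.
\]

Let $\mathcal{A}$ be a constructible sheaf of complex vector spaces on $W$ that is locally constant on $W\setminus\Delta$ and on $\Delta\setminus\{0\}$. It is an extension of its restriction to $\Delta$ by the extension by zero of its restriction to $W\setminus\Delta$. Apply Lemma \ref{lem-acampo} to the normalization of $\Delta$ for the first sheaf, and to an embedded resolution of $\Delta\cup\{uw=0\}$ for the second. This shows that the weight of $(\RPsi_u(\mathcal{A}\otimes\cF_w))_0$ is a linear function of the ranks of $\mathcal{A}$ on $W\setminus\Delta$ and on the branches of $\Delta$.

By \eqref{eq-fiber}, we may therefore compute the weight after replacing $\mathcal{G}$ by the virtual sheaf
\[
\chi_0\,[\Cc_W]+(-1)^{n-1}[\Phi_*\Cc_\Gamma].
\]
The first term contributes nothing, by \eqref{eq-zero}. By Lemma \ref{lem-acampo} in dimension one, a branch $\gamma$ of $\Gamma$ contributes $\ord_\gamma(\ell)\,\delta_{\ord_\gamma(f)/\ord_\gamma(\ell)}$ to the weight of $\Phi_*\Cc_\Gamma$. These contributions add up to $P(f)$ by Theorem \ref{thm-teissier}(1). So the right-hand side of \eqref{eq-diff} is $(-1)^{n-1}P(f)$.
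\end{proof}

\subsection{The largest atom}

Let $e_i$ be the order of $J(f)$ along $D_i$. The invertible sheaves $\mm\cO_M$ and $J(f)\cO_M$ are generated by global sections. Their classes are
\[
h=-\sum m_iD_i\qquad\text{and}\qquad \xi=-\sum e_iD_i .
\]
In this subsection, sums are taken over the indices with $m_i>0$. The corresponding $D_i$ are projective.

\begin{lemma}
\label{lem-inter}
For $0\leq k\leq n-1$, we have
\[
P_k(f)=\sum_im_i\,\big(\xi^k\,h^{n-1-k}\cdot D_i\big)\,\delta_{1+e_i/m_i}.
\]
\end{lemma}

\begin{proof}
Let first $k=n-1$. The derivatives of $f$ in the directions of $H$ span a generic subspace of dimension $n-1$ in the linear system generating $J(f)\cO_M$. By Bertini's theorem they cut out a smooth curve on $M$, which is the strict transform of $\Gamma$. This curve meets $E$ transversally at smooth points of $E$, and $(\xi^{n-1}\cdot D_i)$ of these points lie on $D_i$.

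A branch $\gamma$ through $D_i$ has multiplicity $m_i$, and $J(f)$ has order $e_i$ on it. Along $\gamma$ we have $df=(\partial f/\partial\ell)\,d\ell$, and $\partial f/\partial\ell$ generates the restriction of $J(f)$. Thus
\[
\ord_\gamma(f)=e_i+\ord_\gamma(\ell)=e_i+m_i,
\]
which gives the formula.

For $k<n-1$ we use induction on $n$. By Theorem \ref{thm-teissier}(3), the invertible ideal $J(f)\cO_{\widetilde H}$ is integral over $J(f_{|H})\cO_{\widetilde H}$, so these two ideals are equal. Since $\widetilde H$ has class $h$, the formula for $f_{|H}$ on $\widetilde H$ is the formula for $f$.
\end{proof}

\begin{proposition}
\label{prop-top}
We have $L(f)+1=\max\big(\{2\}\cup\supp\nu_f\big)$.
\end{proposition}

\begin{proof}
On $M$, the functions $|\nabla f|$ and $|x|$ are locally comparable to the moduli of monomials with exponents $e_i$ and $m_i$. Hence $L=L(f)$ equals $\max_ie_i/m_i$, and $L\geq1$. By Proposition \ref{prop-polar} and Lemma \ref{lem-inter}, $\nu_f$ has no mass above $L+1$. This settles the case $L=1$, and we now assume $L>1$.

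Put $p_k=P_k(f)(\{L+1\})$, and consider the effective $\Qq$-divisors
\[
A=\sum_{e_i=Lm_i}m_iD_i,\qquad R=\sum_i(Lm_i-e_i)\,D_i.
\]
They have no common component, and $R$ has class $\xi-Lh$. By Lemma \ref{lem-inter}, $p_k=\xi^kh^{n-1-k}\cdot A$. The cycle $R\cdot A$ is effective with compact support, and the classes $\xi$ and $h$ are base point free. So for $0\leq k\leq n-2$,
\[
p_{k+1}-Lp_k=\xi^k\,h^{n-2-k}\cdot R\cdot A\geq0.
\]
Moreover $p_0\geq0$, and $p_{n-1}>0$ by Theorem \ref{thm-teissier}(2). Therefore
\[
(-1)^{n-1}\nu_f(\{L+1\})=p_{n-1}-p_{n-2}+p_{n-3}-\cdots\geq\Big(1-\frac1L\Big)p_{n-1}>0.\qedhere
\]
\end{proof}

\subsection{Metric invariance}

\begin{theorem}
\label{thm-loj}
Let $f,g:(\Cc^n,0)\to(\Cc,0)$ be holomorphic germs with isolated critical points, with $n\geq2$. Let $\varphi$ be a germ of homeomorphism of $(\Cc^n,0)$ sending $f^{-1}(0)$ onto $g^{-1}(0)$. Suppose that $\varphi$ is bi-Lipschitz or quasiconformal, or more generally that it has a tangent map. Then
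\[
L(f)=L(g).
\]
Moreover,
\[
\sum_{k=0}^{n-1}(-1)^kP_k(f)=\sum_{k=0}^{n-1}(-1)^kP_k(g)
\quad\text{and}\quad
\sum_{k=0}^{n-1}(-1)^k\mu^{(k)}(f)=\sum_{k=0}^{n-1}(-1)^k\mu^{(k)}(g).
\]
\end{theorem}

\begin{proof}
For $n=2$, the multiplicity and the Jacobian Newton polygon are invariants of the embedded topological type \cite{Te77}, and the statement follows.

Let $n\geq3$. Then $f$ and $g$ are irreducible, and $\varphi$ has a tangent map by Example \ref{ex-tangent}. Theorem \ref{thm-main} gives $\nu_f=\nu_g$. The first equality follows from Proposition \ref{prop-top} and the second from Proposition \ref{prop-polar}. The third is obtained from the second by taking total masses, using Theorem \ref{thm-teissier}(1).
\end{proof}

The least integer $r$ such that $f$ is topologically determined by its $r$-jet is $\lfloor L(f)\rfloor+1$ \cite{Te77}. It is therefore also an invariant of the ambient bi-Lipschitz, or quasiconformal, type of the zero set.

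\begin{example}
Consider the Brian\c con--Speder family \cite{BS}
\[
f_s=z^5+sy^6z+y^7x+x^{15}.
\]
It is topologically trivial near $s=0$, and $\mu^{(1)}(f_s)=4$. One has $\mu^{(2)}(f_0)=28$, whereas $\mu^{(2)}(f_s)=26$ for small $s\neq0$. The total masses of $\nu_{f_0}$ and $\nu_{f_s}$ are thus $25$ and $23$. So no quasiconformal germ of $(\Cc^3,0)$ sends $f_0^{-1}(0)$ onto $f_s^{-1}(0)$. This also shows that the existence of a tangent map cannot be omitted from Theorem \ref{thm-main}.
\end{example}

\begin{remark}
Proposition \ref{prop-top} has no analogue at the lower end of the support. The mass of $\nu_f$ at the multiplicity $d$ is the Euler characteristic of the complement of the projectivized tangent cone. This number can vanish, for instance when the initial form of $f$ is $x^2z-y^2w$. Theorem \ref{thm-main} therefore does not by itself decide the metric form of Zariski's question.
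\end{remark}

\end{document}
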